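\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ba}{\mathbb A}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bK}{\mathbf K}
\newcommand{\sw}{\mathsf w}
\newcommand{\se}{\mathsf e}
\newcommand{\rP}{\mathrm P}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
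\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title[Quaternionic Fourier coefficients]{Quaternionic Fourier coefficients and the Ichino--Ikeda formula for the Ginzburg--Rallis period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a quaternion algebra $D$, we describe the Fourier coefficients of the Jacquet--Langlands transfer to $\GL_{k,D}$ of a cuspidal representation of $\PGL_{2k}$ by theta integrals. For $k=3$ we prove an identity of relative characters over every local field of characteristic zero. We deduce the exact formula, conjectured by Wan and Zhang, that relates the Ginzburg--Rallis period of a tempered cusp form to the central exterior cube $L$-value. In particular, this value is non-negative.
\end{abstract}

\maketitle
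\tableofcontents

\section{Introduction}

The Whittaker coefficient of a cusp form on $\GL_n$ factors into local pieces, and its size is given exactly by an adjoint $L$-value. On an inner form $\GL_{k,D}$, Whittaker functionals are rarely unique, and this description breaks down. Cai \cite{Cai} studied a family of exceptions, the quaternionic Speh representations. He remarks that the trace formula, which establishes the global Jacquet--Langlands correspondence, gives little access to Fourier coefficients. Here we take $D$ to be a quaternion algebra and study these coefficients for the transfer of an arbitrary cuspidal representation of $\PGL_{2k}$. For $k=3$ the outcome is an exact formula for a central $L$-value.

Let $F$ be a number field, $\psi$ a non-trivial character of $F\bs\ba$, and $D$ a quaternion algebra over $F$, possibly split. Let $\pi$ be a cuspidal representation of $\PGL_{2k}(\ba)$. We write $\pi_D$ for its transfer to $\GL_{k,D}(\ba)$, with $\pi_D=0$ if there is none. Let $U\subset\GL_{k,D}$ be the group of upper unitriangular matrices, and put $\psi_U(u)=\psi(\sum\tr u_{i,i+1})$. The diagonally embedded $D^\times$ fixes $\psi_U$, so every $\phi\in\pi_D$ gives an automorphic function on $D^\times(\ba)$:
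\[
\cF_\phi(h)=\int_{[U]}\phi(uh)\psi_U(u)\,du .
\]

When $k=1$ we have $\cF_\phi=\phi$, and Shimizu \cite{Shi} realized $\overline{\pi_D}\otimes\pi_D$ as the theta lift of $\pi$ to the quadratic space $D$. For general $k$, we restrict $\phi\in\pi$ to $\GSp_{2k}$ and integrate it against the theta series of a Schwartz function $\varphi$ on $D(\ba)^k$. This produces a function $\Theta(\phi\otimes\varphi)$ on $D^\times(\ba)^2$; see \eqref{eq:theta}.

When $k=3$, put $Q=D^\times U$, let $\rP Q$ be its quotient by the center, and extend $\psi_U$ trivially on $D^\times$ to a character $\psi_Q$. The mean value of $\cF_\phi$ is, up to the volume, the \emph{Ginzburg--Rallis period}
\[
\cP(\phi)=\int_{[\rP Q]}\phi(r)\psi_Q(r)\,dr .
\]
This period and the Petersson product $\la\ ,\ \ra$ on $[\PGL_{3,D}]$ are taken with Tamagawa measures. Local measures are fixed in Section \ref{sec:groups}. Let $S$ be a finite set of places containing the Archimedean places, the places above $6$, and those where $\psi$, $D$ or $\pi$ ramifies. We prove the following.

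\begin{Thm}\label{thm:main}
Let $\pi$ be a cuspidal representation of $\PGL_{2k}(\ba)$.
\begin{enumerate}
\item (Period formula) Suppose that $k=3$ and that $\pi_v$ is tempered for $v\in S$. If $\phi\in\pi_D$ is unramified outside $S$, then
\[
|\cP(\phi)|^2=\frac16\cdot\frac{\prod_{j=2}^6\zeta^S(j)}{\zeta^S(2)^2}\cdot
\frac{L^S(\frac12,\pi,\wedge^3)}{L^S(1,\pi,\mathrm{Ad})}
\int^*_{\rP Q(F_S)}\la\pi_D(r)\phi,\phi\ra\,\psi_Q(r)\,dr .
\]
The star denotes the usual regularization, recalled in Section \ref{sec:characters}.
\item (Fourier coefficients) For every $k$, the functions $\Theta(\phi\otimes\varphi)$ with $\phi\in\pi$ and the functions $\overline{\cF_{\phi_1}(h_1)}\cF_{\phi_2}(h_2)$ with $\phi_1,\phi_2\in\pi_D$ have the same closed span, for uniform convergence on compact sets. In particular, $\pi$ transfers to $\GL_{k,D}$ if and only if $\Theta$ is non-zero on $\pi$.
\end{enumerate}
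\end{Thm}

\begin{Cor}\label{cor:positive}
Let $\pi$ be a cuspidal representation of $\PGL_6(\ba)$ that is tempered at the places in $S$. Then $L^S(\frac12,\pi,\wedge^3)\ge0$. The inequality is strict exactly when $\cP$ is non-zero on some $\pi_D$.
\end{Cor}

Ginzburg and Rallis \cite{GR} found an integral representation of the exterior cube $L$-function and predicted that $\cP$ detects its central value. Part (1) is the quantitative form of this prediction conjectured by Wan and Zhang \cite[Section 1.3]{WZ}. The number $6$ is the order of the center of the dual group, and temperedness is what makes the local integrals defined. Wan \cite{W1,W2} developed the local theory of the model. For split $D$, Pollack, Wan and Zydor \cite{PWZ} proved that $\cP\ne0$ implies $L(\frac12,\pi,\wedge^3)\ne0$, provided $L(\frac32,\pi,\wedge^3)\ne0$. The analogue of part (1) for triple products is Ichino's formula \cite{I2}, which refines the theorem of Harris and Kudla \cite{HK}. Both rest on Shimizu's theorem, and part (2) is our substitute for it.

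The proof compares two relative trace formulas. One is the Kuznetsov formula of $\GL_{k,D}$. The other, on $\GL_{2k}$, is the formula of Jacquet and Rallis for symplectic periods \cite{JR} with a theta series inserted. In both, the regular orbits are indexed by $(D^\times)^k$. (A relative trace formula for another strongly tempered model is the subject of \cite{MaW}.) We show that the two families of orbital integrals obey the same Fourier inversion formula. This gives the fundamental lemma and, for $k=3$, the matching of the most singular orbits. The idea of using Fourier inversion and supports in this way comes from Jacquet's work on Kloosterman integrals \cite{J1,J2}.

The constant in part (1) comes from a local identity, Theorem \ref{thm:local}. Following the strategy of Beuzart-Plessis for unitary groups \cite{BP}, we obtain it by comparing the Plancherel expansions of the singular orbital integrals. To separate the terms of these expansions we use a global argument in the non-Archimedean case and gamma factors in the Archimedean case. Neither a full smooth transfer nor local multiplicity one for $(Q,\psi_Q)$ is needed.

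Section \ref{sec:prelim} fixes notation. Orbital integrals are compared in Section \ref{sec:local}, and Theorem \ref{thm:main}(2) is proved in Section \ref{sec:global}. Section \ref{sec:identity} contains the local character identity, and Section \ref{sec:period} the period formula. Appendix \ref{app} proves the result on supports that allows us to work with regular test functions.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim} and \ref{sec:local}, $F$ is a local field of characteristic zero unless stated otherwise.

\subsection{Groups and measures}\label{sec:groups}
We use the following notation.
\begin{itemize}
\item $\nr$ and $x\mapsto x^\iota$: the norm and the main involution of $D$. On $M_k(D)$, $\tr$ and $\det$ are the reduced trace and norm. We put $\epsilon=1$ if $D$ is split and $\epsilon=-1$ otherwise.
\item $G=\GL_{2k}$ and $G'=\GL_{k,D}$, with common center $Z$. A prefix $\rP$ denotes the quotient by $Z$.
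\item $\sw\in G'$: the antidiagonal permutation matrix. We transport $\psi_U$ to $U^-=\sw U\sw$.
\item $N\subset G$: the \emph{lower} unitriangular group, with $\psi_N(n)=\psi(\sum n_{j+1,j})$. The subgroup $N_1$ consists of the elements whose diagonal $2\times2$ blocks are trivial.
\item $V=F^{2k}$: the space of row vectors, viewed as an orthogonal sum of $k$ standard symplectic planes. We put $H=\GSp(V)$ and $H_1=\Sp(V)$. An element $\sigma\in H_1$ is identified with its rows $(p_1,q_1,\dots,p_k,q_k)$, which form a symplectic basis with $\la p_i,q_i\ra=1$.
\item $d(\nu)=\diag(1,\nu,\dots,1,\nu)\in H$, and $t(x)=\diag(1,\nr x_1,\dots,1,\nr x_k)$ for $x\in(D^\times)^k$.
\end{itemize}

Matrix algebras and symplectic spaces carry the measures that are self-dual for $\psi(\tr XY)$ and $\psi(\la\ ,\ \ra)$. Unipotent groups carry product measures. On $Z$ and $D^\times$ we use $dz/|z|$ and $dx/|\nr x|^2$, and on $G$ and $G'$ we use $dX/|\det X|^{2k}$. A set of tuples of vectors defined by prescribing some of their pairings carries the Gelfand--Leray measure. This applies to $H_1$, and on $H=H_1d(F^\times)$ we use $d\sigma\,d\nu/|\nu|$. Over a number field, these local measures multiply to the Tamagawa measures of $H_1$, $\rP G$, $\rP G'$, $\rP H$ and $\rP Q$.

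\subsection{The Weil representation}
Let $\omega$ be the Weil representation of $H_1$ on the Schwartz space $\cS(D^k)$. We write $\delta_x^\sigma\varphi=\delta_x^{p,q}\varphi=(\omega(\sigma)\varphi)(x)$. For $b$ symmetric and $a\in\GL_k(F)$,
\begin{equation}\label{eq:weil}
\delta_x^{p,q+bp}=\psi\Big(\tfrac12\sum b_{ij}\tr x_ix_j^\iota\Big)\delta_x^{p,q},\qquad
\delta_{ax}^{ap,\,{}^ta^{-1}q}=|\det a|^{-2}\delta_x^{p,q}.
\end{equation}
For $k=1$ we also have
\begin{equation}\label{eq:weyl}
\delta^{q,-p}_{-y^\iota}=\epsilon\int_D\delta_x^{p,q}\,\psi(\tr xy)\,dx .
\end{equation}
For $h=(h_1,h_2)\in(D^\times)^2$ put $\nu=\nr h_2/\nr h_1$ and $d_h=d(\nu)$. The formula
\[
\omega(d_h,h)\varphi(x)=|\nu|^k\varphi(h_1^{-1}xh_2)
\]
extends $\omega$ to the group of pairs $(\sigma d_h,h)$. For $z\in Z$, the pair $(z,(1,z))$ acts trivially.

\subsection{The Jacquet--Langlands correspondence}\label{sec:JL}
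We use the global correspondence for the discrete spectrum \cite{Ba,BR}, which is reviewed in \cite{Cai}. For cuspidal $\pi$, the transfer $\pi_D$ exists if and only if all its local transfers exist. It is then cuspidal and has multiplicity one.

Locally, the tempered dual of $\rP G'$ is identified with a union of components of the tempered dual of $\rP G$. This identification preserves standard gamma factors. For our Haar measures it also preserves the Plancherel measure \cite{AP,HII}. If $F$ is non-Archimedean, the correspondence is compatible with cuspidal supports: a cuspidal representation of $\GL_{l,D}$ is replaced by the cuspidal support of the corresponding discrete series of $\GL_{2l}$. Hence an element $z$ of the Bernstein center of $G$ defines one for $G'$, again called $z$, and the two act by the same scalar on corresponding unitary representations.

\subsection{Orbital integrals}
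Let $f'\in\cS(M_k(D))$ and $\Phi\in\cS(M_{2k}(F)\times D^k)$. We regard $\Phi$ as a function on $M_{2k}(F)=V^{2k}$ with values in $\cS(D^k)$. For $x\in(D^\times)^k$ define
\begin{align*}
O(x;f')&=\int_{U^-\times U}f'(u_1\diag(x)u_2)\,\psi_U(u_1)\psi_U(u_2)\,du_1\,du_2,\\
O(x;\Phi)&=|\det t(x)|\int_{N_1\times H_1}\delta_x^\sigma\Phi(n\,t(x)\sigma)\,\psi_N(n)\,dn\,d\sigma .
\end{align*}
Gaussian elimination and the symplectic Gram--Schmidt process show that
\[
G'^\circ=U^-(D^\times)^kU,\qquad G^\circ=N_1\{\diag(1,a_1,\dots,1,a_k)\}H_1
\]
are Zariski open, and that both product decompositions are isomorphisms of varieties.

\begin{Def}
The pair $(f',\Phi)$ \emph{matches} if $O(x;f')=O(x;\Phi)$ for all $x$. A matching pair is \emph{regular} if $f'$ and $\Phi$ are compactly supported in $G'^\circ$ and $G^\circ$.
\end{Def}

Matching is preserved when both functions are multiplied by a function of $\det$. It is also preserved by $hf'(g)=f'(h_1^{-1}gh_2)$ and $h\Phi(g)=\omega(d_h,h)\Phi(gd_h)$, because on both sides this replaces $O(x)$ by $O(h_1^{-1}xh_2)$. The case $h=(1,z)$ shows that it is preserved by central translations.

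\begin{Lem}\label{lem:regular}
Every $\xi\in C_c^\infty((D^\times)^k)$ is the orbital integral of a regular pair. Every $f'\in C_c^\infty(G'^\circ)$ belongs to a regular pair, and so does a dense set of $\Phi\in C_c^\infty(G^\circ,\cS(D^k))$.
\end{Lem}

\begin{proof}
For the first claim use the product decompositions. On $G^\circ$ take $\Phi(na\sigma)=f_1(n)f_2(a)f_3(\sigma)\omega(\sigma)^{-1}\xi$ with suitable scalar functions $f_i$. The claim about $f'$ follows. Given any $\Phi$, multiply $\omega(\sigma)\Phi(na\sigma)$ by an exhausting sequence of cutoff functions on $D^k$. The resulting functions tend to $\Phi$ and have compactly supported orbital integrals.
\end{proof}

Call a distribution $B$ \emph{spectral} if there is an irreducible admissible $\pi$ such that $B(f)$ depends only on $\pi(f)$. The next result is proved in Appendix \ref{app}.

\begin{Prop}\label{prop:support}
\begin{enumerate}
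\item A spectral distribution on $G'$ that is equivariant under $U^-\times U$ in the same way as $O(x;\cdot)$ and vanishes on $G'^\circ$ is zero.
\item A spectral distribution on $G$ that is left $(N,\psi_N^{\pm1})$-equivariant and vanishes on $G^\circ$ is zero.
\end{enumerate}
\end{Prop}

\section{Comparison of orbital integrals}\label{sec:local}

\subsection{The inversion formula}
Write $\widehat f(Y)=\int f(X)\psi(\tr XY)\,dX$ on either matrix algebra. If $X\in M_{2k}(F)$ has rows $w_j$, we identify $Y$ with the vectors $v_j$ for which $\tr XY=\sum\la w_j,v_j\ra$. A vertical bar, as in $\Phi(w_1,w_2\,|\,v_3,v_4)$, means that the rows after the bar have been Fourier transformed. For a subspace $E\subset V$ we have
\begin{equation}\label{eq:poisson}
\int_{w_0+E}f(w)\psi(\la w,v_0\ra)\,dw=\int_{v_0+E^\perp}\widehat f(v)\psi(\la v-v_0,w_0\ra)\,dv .
\end{equation}
Put $f'^*(g)=\widehat{f'}(g^{-1})$ and $\Phi^*(g)=\epsilon^k\widehat\Phi(g^{-1})$. Their orbital integrals are defined, since $\det$ is constant on each orbit.

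For $G'$, let $\cT_k=\cS(M_k(D))$. For $G$, let $\cT_k$ be the space of Hausdorff coinvariants of $\cS(V^{2k}\times D^k)$ under the action $\Phi(g)\mapsto\omega(\sigma)\Phi(g\sigma)$ of $H_1$. This space is canonically the same for all symplectic spaces of dimension $2k$. In both cases $\cT_0=\mathbb C$.

\begin{Prop}\label{prop:inversion}
For each of the two groups there are operators $R_x,L_y:\cT_k\to\cT_{k-1}$, indexed by $x,y\in D^\times$, with the following properties.
\begin{enumerate}
\item If $k\ge3$, then $R_xL_y=L_yR_x$ on $\cT_k$.
\item On $\cT_2$ we have $R_xL_y=\psi(-\tr x^{-1}y^{-1})L_yR_x$.
\item For $f\in\cT_1$ there is $\xi\in\cS(D)$ with $R_xf=\xi(x)$ and $L_yf=\widehat\xi(y)$.
\item For $f\in\cT_k$,
\[
R_{x_k}\cdots R_{x_1}f=\prod|\nr x_i|^{2(k-i)}O(x;f),\quad
L_{y_1}\cdots L_{y_k}f=\prod|\nr y_i|^{2(i-1)}O(y^{-1};f^*).
\]
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{The group $G'$.} With $b,c\in D^{k-1}$, define
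\begin{align*}
R_xf'(X)&=|\nr x|^{2k-2}\int f'\left(\begin{pmatrix}1&\\c&1\end{pmatrix}\begin{pmatrix}x&\\&X\end{pmatrix}\begin{pmatrix}1&b\\&1\end{pmatrix}\right)\psi(\tr(b_1+c_1))\,db\,dc,\\
\widehat{L_yf'}(X)&=|\nr y|^{2k-2}\int\widehat{f'}\left(\begin{pmatrix}1&-b\\&1\end{pmatrix}\begin{pmatrix}X&\\&y\end{pmatrix}\begin{pmatrix}1&\\-c&1\end{pmatrix}\right)\psi(\tr(b_{k-1}+c_{k-1}))\,db\,dc .
\end{align*}
Then (3) and (4) are immediate. Let $e$ denote a column ${}^t(0,\dots,0,1)$ of the appropriate length. Fourier inversion in $c$ gives
\[
L_yf'(X)=\int f'\big((X,ey^{-1})u\,\big|\,u^{-1}ey\big)\psi_U(u)\,du ,
\]
where $u$ runs over the unipotent radical of type $(k-1,1)$. For $k\ge3$, both composites in (1) are therefore equal to
\[
|\nr x|^{2k-4}\int f'\left(\begin{pmatrix}x&0&0\\cx&X&ey^{-1}\end{pmatrix}u\,\middle|\,u^{-1}ey\right)\psi(\tr c_1)\psi_U(u)\,dc\,du ,
\]
with $u$ of type $(1,k-2,1)$. For $k=2$ we find
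\begin{align*}
R_xL_yf'&=\int_Uf'\big((x,y^{-1})u\,\big|\,u^{-1}\,{}^t(0,y)\big)\psi_U(u)\,du,\\
L_yR_xf'&=\int_Uf'\big((x,0)u\,\big|\,u^{-1}\,{}^t(x^{-1},y)\big)\psi_U(u)\,du .
\end{align*}
Translating $u_{12}$ by $x^{-1}y^{-1}$ proves (2).

\emph{The group $G$.} Put $a=\nr x$ and $a'=\nr y$. Let $\Pi$ be the plane spanned by $w_1,w_2$, and $\Pi'$ the plane spanned by $v_{2k-1},v_{2k}$. Applying $\delta$ in the variable attached to one plane leaves a vector in the Weil representation of its orthogonal complement. Abbreviate $\delta_x=\delta_x^{w_1,w_2/a}$ and $\delta'_y=\epsilon\,\delta_{-y^\iota}^{v_{2k},-v_{2k-1}/a'}$. Define
\begin{align*}
R_xΦ(w')&=|a|^{2-2k}\int_{\la w_1,w_2\ra=a}\int_{\Pi^{2k-2}}\delta_x\Phi(w_1,w_2,w'+u)\,\psi(\la w_1,u_3\ra/a)\,du,\\
\widehat{L_y\Phi}(v')&=|a'|^{2-2k}\int_{\la v_{2k-1},v_{2k}\ra=a'}\int_{\Pi'^{2k-2}}\delta'_y\widehat\Phi(v'+u,v_{2k-1},v_{2k})\,\psi(\la v_{2k},u_{2k-2}\ra/a')\,du .
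\end{align*}
Here $u_j$ is the vector added in position $j$, and the entries of $w'$ and $v'$ lie in $\Pi^\perp$ and $\Pi'^\perp$. The inner integrals are elements of $\cT_{k-1}$ that decrease rapidly in the outer variables.

Rescaling $w_2$ by $a$ contributes $|a|^{2k-1}$, and writing $u$ in the basis $w_1,w_2$ contributes $|a|^{2k-2}$. This gives the first formula in (4). The second follows in the same way from two remarks: the basis dual to $(p,aq)$ is $(q,-p/a)$, and $\delta_{-y^\iota}^{-p/a,-aq}=|a|^2\delta_x^{p,q}$ when $y=x^{-1}$.

For $k=1$ put $\xi(x)=\int_{\la p,q\ra=1}\delta_x^{p,q}\Phi(p\,|\,q)$, which is a Schwartz function. Formula \eqref{eq:poisson} on the lines $q+Fp$ gives $R_x\Phi=\xi(x)$. On the lines $p+Fq$ it gives $L_y\Phi=\epsilon\int\delta_{-y^\iota}^{q,-p}\Phi(p\,|\,q)$, and this is $\widehat\xi(y)$ by \eqref{eq:weyl}. So (3) holds. The same computation at $y=0$ reads
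\begin{equation}\label{eq:zero}
\int_DR_z\Phi\,dz=\epsilon\int_V\int_F\delta_0^p\,\widehat\Phi(\beta p,-p)\psi(\beta)\,d\beta\,dp ,
\end{equation}
where $\delta_0^p=\delta_0^{p,q}$ does not depend on $q$.

For $k\ge2$, Fourier inversion in $u$ gives
\[
L_y\Phi(w')=|a'|^{2-2k}\int\delta'_y\Phi(w'_1,\dots,w'_{2k-3},w'_{2k-2}-v_{2k}/a'\,|\,v_{2k-1},v_{2k}).
\]
If $k\ge3$, both composites in (1) now have the same integrand, integrated over pairs of orthogonal planes $\Pi,\Pi'$ with their bases. The self-dual measure on $\Pi^\perp$ is $|a|$ times the Gelfand--Leray measure, and similarly for $\Pi'^\perp$. In either order the total measure is thus $|aa'|^{4-2k}$ times the Gelfand--Leray measure. This proves (1).

If $k=2$, we have
\begin{equation}\label{eq:Rhat}
\widehat{R_x\Phi}(v_3',v_4)=|a|^{-2}\int\delta_x\Phi(w_1,w_2\,|\,v_3'-w_1/a,v_4).
\end{equation}
So both composites integrate $\epsilon\,\delta^\sigma_{(x,-y^\iota)}\Phi(w_1,w_2\,|\,v_3,v_4)$ over the variety
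\[
\la w_1,w_2\ra=a,\quad\la v_3,v_4\ra=a',\quad\la w_2,v_3\ra=1,\quad\la w_1,v_3\ra=\la w_1,v_4\ra=\la w_2,v_4\ra=0 .
\]
In both, $(p_1,p_2)=(w_1,v_4)$. For $L_yR_x$ we have $(q_1,q_2)=(w_2/a,-(v_3+w_1/a)/a')$, while for $R_xL_y$ we have $(q_1,q_2)=((w_2+v_4/a')/a,-v_3/a')$. These differ by $b_{12}=b_{21}=1/aa'$. By \eqref{eq:weil}, the ratio of the integrands is $\psi(-\tr(xy)/aa')=\psi(-\tr x^{-1}y^{-1})$.
\end{proof}

Fix a pair $(f',\Phi)$. Apply $L_{y_{j+1}}\cdots L_{y_k}R_{x_{j-1}}\cdots R_{x_1}$ to both members, and let $\xi_j=\xi_j[x_{<j},y_{>j}]\in\cS(D)$ be the difference of the two functions given by (3). By (1) and (2),
\begin{equation}\label{eq:step}
\xi_j[x_{<j},y_{>j}](x_j)=\psi(-\tr x_j^{-1}y_{j+1}^{-1})\,\widehat\xi_{j+1}[x_{\le j},y_{>j+1}](y_{j+1}).
\end{equation}
Up to positive factors, $\xi_k(x_k)$ is $O(x;f')-O(x;\Phi)$ and $\widehat\xi_1(y_1)$ is $O(y^{-1};f'^*)-O(y^{-1};\Phi^*)$. We conclude:

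\begin{Cor}\label{cor:fourier}
The pair $(f',\Phi)$ matches if and only if $(f'^*,\Phi^*)$ matches.
\end{Cor}

\subsection{The singular orbit}
Let $k=3$. Let $\sw_1$ be the permutation matrix such that $\sw_1\sigma$ has rows $(p_1,p_2,p_3,q_3,q_2,q_1)$. Then $N_H=H_1\cap\sw_1^{-1}N\sw_1$ is a maximal unipotent subgroup of $H_1$.

\begin{Prop}\label{prop:singular}
If $(f',\Phi)$ matches, then
\[
\int_Uf'(\sw u)\psi_U(u)\,du=\epsilon\int_{N_H\bs H_1}\int_N\delta^\sigma_{(0,0,1)}\Phi(n\sw_1\sigma)\psi_N(n)\,dn\,d\sigma .
\]
\end{Prop}

\begin{proof}
Put $A(x;f)=\int_DR_zR_1R_xf\,dz$, so that $A(x;f')=A(x;\Phi)$. We show that the two sides of the proposition are the limits of these functions as $x\to0$.

A change of variables gives
\[
A(x;f')=\int_{D^7}f'\begin{pmatrix}x&xr&b\\lx&1+lxr&b'\\c&c'&z\end{pmatrix}\psi\big(\tr(l(1-b)+(1-c)r+b'+c')\big).
\]
After integration in $b$ and $c$, the integrand decreases rapidly in $l$ and $r$, uniformly in $x$. We may therefore pass to the limit $x=0$. Fourier inversion then sets $b=c=1$, and we obtain the left side.

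Now let $\Psi\in\cT_2$. Combining \eqref{eq:zero} and \eqref{eq:Rhat}, and writing $w_1=p_3+\beta p_2$ and $w_2=q_3$, we get
\[
\int_DR_zR_1\Psi\,dz=\epsilon\int\delta_0^{p_2}\delta_1^{p_3,q_3}\Psi(p_3+\beta p_2,q_3\,|-p_3,-p_2)\,\psi(\beta).
\]
The integral is over $\beta\in F$ and over $\la p_3,q_3\ra=1$, $p_2\perp p_3,q_3$. We integrate over $p_2$ last; for fixed $p_2\ne0$ the convergence is absolute. By \eqref{eq:poisson} for the Lagrangian $Fp_2+Fp_3$, with $w_0=v_0=q_3$, we may move the bar one place to the left.

Take $\Psi=R_x\Phi$ and $a=\nr x$. Let $Y$ be the set of quadruples $(p_1,p_2,p_3,q_3)$ that extend to a symplectic basis $\sigma$. In the definition of $R_x$ write
\[
w_1=p_1,\qquad w_2=aq_1+\tau_1p_1+\lambda p_2,\qquad u_3=\mu'w_1+\mu w_2 ,
\]
and put $\tau_2=\beta+\mu\lambda$ and $\tau_3=\mu'+\mu\tau_1$. The factor $|a|^{-4}$ is cancelled by $|a|$ from $du_3$ and by $|a|^3$ from the three vectors in $\Pi^\perp$. Using \eqref{eq:weil}, we find that $A(x;\Phi)$ equals
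\begin{multline*}
\epsilon\int_Y\int_{F^5}\delta^\sigma_{(x,0,1)}\Phi(p_1,\ aq_1+\tau_1p_1+\lambda p_2,\ p_3+\tau_2p_2+\tau_3p_1+a\mu q_1\,|\,q_3,-p_3,-p_2)\\
\times\psi(\tau_1+\tau_2+\mu(1-\lambda))\,d\tau\,d\lambda\,d\mu .
\end{multline*}
Let $p_1^*,p_2^*$ be the basis dual to $p_1,p_2$ on their span. The integrals in $\tau$ and $\lambda$ are Fourier transforms on this plane, evaluated at $p_1^*-\mu p_2^*$ and at $p_2^*$. They decrease rapidly in $\mu$, $p_1^*$, $p_2^*$ and in the quadruple, uniformly in $x$. Moreover $\sigma$ can be chosen of polynomial size in these quantities. Dominated convergence and Fourier inversion in $(\lambda,\mu)$ show that the limit is
\begin{equation}\label{eq:limit}
\epsilon\int_Y\int_{F^3}\delta^\sigma_{(0,0,1)}\Phi(p_1,\ p_2+\tau_1p_1,\ p_3+\tau_2p_2+\tau_3p_1\,|\,q_3,-p_3,-p_2)\,\psi(\tau_1+\tau_2)\,d\tau .
\end{equation}

On the right side of the proposition, each of the last three rows runs over an affine subspace with a linear phase. Formula \eqref{eq:poisson} replaces them by
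\[
v_4=q_3+\textstyle\sum b_ip_i,\qquad v_5=-(p_3+t_2p_2+t_3p_1),\qquad v_6=-(p_2+t_1p_1),
\]
with phase $\psi(b_3-t_1-t_2)$. As $\sigma\in N_H\bs H_1$, $b$ and $t$ vary, the quadruple $(p_1,-v_6,-v_5,v_4)$ runs over $Y$ with its measure. The factor $\psi(b_3)$ is the resulting change in $\delta_{(0,0,1)}$. The factor $\psi(-t_1-t_2)$ converts the phase of the first three rows into $\psi(\tau_1+\tau_2)$. We arrive at \eqref{eq:limit}.
\end{proof}

\subsection{The fundamental lemma}
In this subsection $F$ is non-Archimedean, with ring of integers $\fo$, uniformizer $\varpi$ and residue field of odd order $q\ge5$. We assume that $\psi$ is unramified and that $D=M_2(F)$, so $G'=G$. Let $\cH$ be the Hecke algebra of $\bK=\GL_{2k}(\fo)$, and put $\varphi^0=\vol(H_1(\fo))^{-1}1_{M_2(\fo)^k}$.

\begin{Thm}\label{thm:FL}
For every $f\in\cH$, the pair $(f,f\otimes\varphi^0)$ matches.
\end{Thm}

Write $v(x)$ for the valuation of $\nr x$. Call $\xi\in\cS(D)$ \emph{$m$-spherical} if $\xi$ is supported in $v\ge m$ and $\widehat\xi$ is supported in $v\ge-m$.

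\begin{Lem}\label{lem:uncertainty}
Let $\xi\ne0$ be supported in $v\ge m$.
\begin{enumerate}
\item There is $y\in\supp\widehat\xi$ with $v(y)\le-m$.
\item If $\xi$ is $m$-spherical, then $\xi$ and $\widehat\xi$ are $\fo^\times$-invariant. Moreover, for each $x\in D^\times$ there is $y\in\supp\widehat\xi$ with $v(y)=-m$ and $|\tr xy|^2\ge|\nr xy|$.
\end{enumerate}
\end{Lem}

\begin{proof}
In the Weil representation of $\SL_2(F)$, support conditions on $\xi$ and $\widehat\xi$ express invariance under subgroups of two opposite unipotent groups. If (1) failed, these subgroups would generate $\SL_2(F)$. Then $\xi$ would be supported on $\nr=0$, which is impossible. In the spherical case they generate a $\GL_2(F)$-conjugate of $\SL_2(\fo)$. This gives the invariance under $\fo^\times$, and it shows that $\widehat\xi(y)$ is a multiple of $\xi(\varpi^my^\iota)$.

The function $\zeta(z)=\widehat\xi(x^{-1}z)$ is $l$-spherical, where $l=v(x)-m$. Choose $z\in\supp\zeta$ with $T=|\tr z|$ maximal. Then $|\tr|\le q^lT$ on $\supp\widehat\zeta$, so $\zeta$ is invariant under translation by scalars $t$ with $|t|\le q^{-l}/T$. The maximality of $T$ forces $T^2\ge q^{-l}$. Let $|t_0|=q^{-l}/T$ and $t=t_0t'$ with $t'\in\fo$. Modulo $\varpi$, the functions
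\[
\varpi^{-l}\nr(z+t)=\varpi^{-l}(\nr z+t\tr z+t^2)\qquad\text{and}\qquad\tr(z+t)/\tr z
\]
are non-zero polynomials in $t'$ of degrees at most $2$ and $1$. Since $q>3$, both are units for some $t'$. Take $y=x^{-1}(z+t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FL}]
We first treat the characteristic function $f$ of $M_{2k}(\fo)$. Leading minors and Pfaffians of integral matrices are integral. So both orbital integrals vanish unless $v(x_1)+\dots+v(x_j)\ge0$ for all $j$. If all $v(x_i)=0$, elimination divides only by units, and both equal $1_{M_2(\fo)^k}(x)$. Finally, $\widehat f=f$ shows that $\widehat\xi_1[y_{>1}](y_1)=0$ unless $\sum v(y_i)\ge0$.

Suppose that the orbital integrals differ at $x$, and choose $x$ with $m=(v(x_1),\dots,v(x_k))$ lexicographically minimal. Then $m_1\ge0$ and $\sum m_i\ge0$. We will show that $m=0$, which is a contradiction.

Let $x'_{<j}$ have valuations $m_{<j}$. Then every $\xi_j[x'_{<j},y_{>j}]$ is supported in $v\ge m_j$. Indeed, by \eqref{eq:step} an invertible point of its support can be completed to a point where the orbital integrals differ. If in addition $v(y_i)=-m_i$ for $i>j$, then $\xi_j$ is $m_j$-spherical. Otherwise we could choose $y_j\in\supp\widehat\xi_j$ with $v(y_j)<-m_j$. By \eqref{eq:step} and Lemma \ref{lem:uncertainty}(1), we could continue with $v(y_i)\le-m_i$ for $i=j-1,\dots,1$. We would reach $\widehat\xi_1(y_1)\ne0$ with $\sum v(y_i)<0$.

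Starting from $x$, use \eqref{eq:step} and Lemma \ref{lem:uncertainty}(2) to choose $y_k,\dots,y_1$ in turn, with
\[
\widehat\xi_j(y_j)\ne0,\qquad v(y_j)=-m_j,\qquad|\tr x_{j-1}y_j|^2\ge|\nr x_{j-1}y_j|\quad(j>1).
\]
The last step gives $\sum m_i=0$. In \eqref{eq:step}, replace $x_j$ by $x_j/u$ and $y_{j+1}$ by $y_{j+1}/u'$, where $u,u'\in\fo^\times$. The left side does not depend on $u$, and the last factor does not depend on $u'$. Hence $\tau=\tr x_j^{-1}y_{j+1}^{-1}$ satisfies $\psi(\tau(u-1)(u'-1))=1$ for all units $u,u'$, and so $\tau\in\fo$. Since $|\nr x_jy_{j+1}|^{-1}\le|\tau|^2$, we get $m_j\le m_{j+1}$. Together with $m_1\ge0$ and $\sum m_i=0$, this gives $m=0$.

Now let $\mathcal M\subset\cH$ be the space of functions for which the theorem holds. It is graded by the valuation of $\det$ and stable under central translations. By the first part it contains $1_\bK$. For homogeneous $f$, the function $f^*$ is a non-zero multiple of $f*1_\bK^*$. By Corollary \ref{cor:fourier}, $\mathcal M$ is stable under convolution with the homogeneous components of $1_\bK^*$. The local functional equation \cite{GJ} computes their Satake transforms. Up to non-zero constants and a central translation, they are the coefficients of the power series
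\[
\prod_{j=1}^{2k}\frac{1-\alpha_j^{-1}X}{1-q^{-1}\alpha_j^{-1}X}.
\]
The logarithm of this series has coefficients $r^{-1}(q^{-r}-1)\sum_j\alpha_j^{-r}$. These power sums and the central translations generate $\cH$. Hence $\mathcal M=\cH$.
\end{proof}

\section{The global comparison}\label{sec:global}

Let $F$ be a number field and put $\theta(\varphi)=\sum_{x\in D^k}\varphi(x)$. Let $K$ be a function on $G(F)\bs G(\ba)$ with values in $\cS(D(\ba)^k)$, and let $K'$ be a function on $(G'(F)\bs G'(\ba))^2$. For $h\in D^\times(\ba)^2$ define
\begin{align}
\Theta(K)(h)&=\int_{[H_1]}\theta\big(\omega(\sigma d_h,h)K(\sigma d_h)\big)\,d\sigma,\label{eq:theta}\\
\cF(K')(h)&=\int_{[U^-]\times[U]}K'(u_1h_1,u_2h_2)\psi_U(u_1)^{-1}\psi_U(u_2)\,du_1\,du_2 .\notag
\end{align}
Note that $\cF(\overline{\phi_1}\otimes\phi_2)=\overline{\cF_{\pi_D(\sw)\phi_1}}\otimes\cF_{\phi_2}$.

\subsection{The geometric expansions}
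For compactly supported adelic test functions, put
\[
K_{f'}(g_1,g_2)=\sum_{\gamma\in G'(F)}f'(g_1^{-1}\gamma g_2),\qquad
K_\Phi(g)=\int_{[N]}\sum_{\gamma\in G(F)}\Phi(n^{-1}\gamma g)\psi_N(n)^{-1}dn .
\]

\begin{Lem}\label{lem:geometric}
If $f'$ and $\Phi$ are supported in $G'^\circ$ and $G^\circ$ at one place, then
\[
\cF(K_{f'})(h)=\sum_{x\in(D^\times)^k}O(h_1^{-1}xh_2;f'),\qquad
\Theta(K_\Phi)(h)=\sum_{x\in(D^\times)^k}O(h_1^{-1}xh_2;\Phi).
\]
\end{Lem}

\begin{proof}
We may assume $h=1$. The first formula follows from the decomposition of $G'^\circ(F)$. In the second, the decomposition of $G^\circ(F)$ unfolds the integrals over $[N_1]$ and $[H_1]$. There remain sums over $a\in(F^\times)^k$ and $x\in D^k$, and an integral over the entries $\beta_i=n_{2i,2i-1}$. Move these entries across $\diag(1,a_1,\dots,1,a_k)$ into $H_1$. By \eqref{eq:weil} they contribute the character $\psi(\pm\sum\beta_i(1-\nr x_i/a_i))$. So only the terms with $a_i=\nr x_i$ survive.
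\end{proof}

\subsection{The cuspidal terms}
A \emph{global regular pair} is a tensor product of regular pairs at the places in $S$ and of the pairs $(1_{\bK_v},1_{\bK_v}\otimes\varphi_v^0)$ elsewhere. Integrate $K_{f'}$ and $K_\Phi$ over $[Z]$, and project orthogonally to $\pi_D$ and $\pi$ in the last variable. Call the results $K_{f',\pi}$ and $K_{\Phi,\pi}$. The first lies in the completed tensor product $\overline{\pi_D}\mathbin{\widehat\otimes}\pi_D$.

\begin{Prop}\label{prop:cuspidal}
For every global regular pair, $\cF(K_{f',\pi})=\Theta(K_{\Phi,\pi})$.
\end{Prop}

\begin{proof}
By Theorem \ref{thm:FL} and Lemma \ref{lem:geometric}, we have $\cF(K_{f'})=\Theta(K_\Phi)$. This remains true after integrating over $[Z]$ and applying any element of the Hecke algebra $\cH^S$ in the last variable. It remains to isolate $\pi$. In contrast with \cite{BLZZ}, we must do so with $\cH^S$ alone.

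For an integral ideal $\mathfrak a$ prime to $S$, let $t_{\mathfrak a}\in\cH^S$ act on each unramified $\Sigma$ by the $\mathfrak a$-th coefficient of $L^S(s,\Sigma\times\pi^\vee)$. It is supported on integral matrices whose determinant generates $\mathfrak a$. Put
\[
t_X=X^{-1}\sum_{\mathfrak a}\beta(\mathrm N\mathfrak a/X)\,t_{\mathfrak a},\qquad\beta\in C_c^\infty(\mathbb R_{>0}).
\]
Since $L^S(s,\pi\times\pi^\vee)$ has a simple pole at $s=1$, we can normalize $\beta$ so that $t_X(\pi)\to1$ as $X\to\infty$.

Let $E$ be a smooth, compactly supported, $\bK^S$-invariant function on $[\rP G]$ or $[\rP G']$. Let $E_\pi$ be its projection to $\pi$ or $\pi_D$. By the spectral decomposition and \cite{MW2,BR}, $E-E_\pi$ is an integral over unitary representations $\Sigma$. Each has the Satake parameters and the infinitesimal character $\lambda_\Sigma$ of an isobaric sum $\boxplus\,\tau_i|\cdot|^{r_i}\ne\pi$, where the $\tau_i$ are unitary cuspidal and $-k\le r_i\le k$. The level of $E$ bounds the conductors of the $\tau_i$.

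The central characters are trivial, so $L^S(s,\Sigma\times\pi^\vee)$ is entire \cite{MW2}. In every vertical strip it is bounded by a polynomial in $|s|$ and $\|\lambda_\Sigma\|$, by the convexity bound \cite{GS,Br}. Mellin inversion gives
\[
t_X(\Sigma)\ll_AX^{-A}(1+\|\lambda_\Sigma\|)^{B(A)}\qquad\text{for every }A>0 .
\]
The last factor is absorbed by taking derivatives of $E$. Sobolev's inequality now gives
\[
|t_X(E-E_\pi)(g)|\ll_AX^{-A}\|g\|^c .
\]
Here $c$ does not depend on $A$, and the implied constant is a continuous seminorm of $E$.

Fix $h$. Since $\cF$ is an integral over a compact set, its value tends to $\cF(K_{f',\pi})(h)$. For $\Theta$, note that $t_XE$ is supported on points of height $O(X^{c'})$ for some $c'$. On that part of $[H_1]d_h$, the linear forms $\theta\circ\omega(\sigma d_h,h)$ are bounded by a fixed power of $X$ times a fixed seminorm. So the error term tends to zero there. As $K_{\Phi,\pi}$ decreases rapidly, the value of $\Theta$ tends to $\Theta(K_{\Phi,\pi})(h)$.
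\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}
Keep the test functions outside $S$ fixed. As $f'_S$ varies freely, the kernels $K_{f',\pi}$ span a dense subspace of $\overline{\pi_D^{\bK^S}}\mathbin{\widehat\otimes}\pi_D^{\bK^S}$. For $\Phi_S=f_S\otimes\varphi_S$ we have $K_{\Phi,\pi}=\phi\otimes\varphi$. These vectors $\phi$ span a dense subspace of $\pi^{\bK^S}$, because $\pi$ is generic and unramified Whittaker functions do not vanish at $1$.

Let $T$ be a compactly supported measure on $D^\times(\ba)^2$. By Proposition \ref{prop:cuspidal} and Lemma \ref{lem:regular}, the distribution $T(\cF(K_{f',\pi}))$ vanishes on $G'^\circ(F_S)$ if and only if $T(\Theta(K_{\Phi,\pi}))$ vanishes on $G^\circ(F_S)$ for all $\varphi_S$. Proposition \ref{prop:support}, applied at one place at a time, removes the support conditions. Since $S$ may be enlarged, $T$ annihilates one of the two spans if and only if it annihilates the other. The first claim follows from the Hahn--Banach theorem.

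If $\pi_D\ne0$, then it is cuspidal, and some $\cF_\phi$ is non-zero by the Fourier expansion \cite[Section 6.1]{Cai}. This gives the second claim.\qed

\section{A local character identity}\label{sec:identity}

From now on $k=3$. In this section $F$ is local.

\subsection{Relative characters}\label{sec:characters}
We consider Schwartz functions on $G$ and $G'$ on whose support $\det$ stays in a compact subset of $F^\times$. For such an $f$ and a tempered $\pi$ with trivial central character, put $f^\vee(g)=f(g^{-1})$ and $f_\pi(g)=\tr(\pi(g)\pi(f^\vee))$. The Plancherel formula reads
\[
\int_Zf(zg)\,dz=\int f_\pi(g)\,d\mu(\pi).
\]
The integrand is continuous in $\pi$, and the integral converges absolutely in the weak Harish-Chandra Schwartz space. Integration against $\psi_N$ over $N$, and against $\psi_Q$ over $\rP Q$, extend continuously from test functions to that space. These extensions are written $\int^*$. See \cite[Section 2]{BP} for the Plancherel formula and for $N$, and \cite{W1,W2} for $Q$.

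For $\varphi\in\cS(D^3)$, the Siegel--Weil section is $\ff_\varphi(d(\nu)\sigma)=|\nu|^3\delta_0^\sigma\varphi$. Let $u(b)$ and $\sw_3$ be the elements $q_3\mapsto q_3+bp_3$ and $(p_3,q_3)\mapsto(q_3,-p_3)$ of $H_1$. For a section $\ff$ put $\ff^\psi(g)=\int_F\ff(\sw_3u(b)g)\psi(-b)\,db$. By \eqref{eq:weil} and \eqref{eq:weyl},
\begin{equation}\label{eq:section}
\ff_\varphi^\psi(\sigma d_h)=\epsilon\int_{\nr x=1}(\omega(\sigma d_h,h)\varphi)(0,0,x),
\end{equation}
and $\ff^\psi_\varphi$ vanishes on elements whose similitude is not a norm from $D$. For a function $W$ on $\rP G$ with $W(ng)=\psi_N(n)^{-1}W(g)$, the local Ginzburg--Rallis zeta integral at the center is
\[
\mathcal Z(W,\varphi)=\int_{N_H\bs\rP H}W(\sw_1g)\,\ff^\psi_\varphi(g)\,dg .
\]

Let $a,b,c$ be the simple roots of $H$, with $c$ long. The simple roots of $G$ restrict to $a,b,c,b,a$. On the torus of $H$, a tempered $W$ is bounded by $|a|^5|b|^8|c|^{9/2}$ up to logarithms, and it decreases rapidly when a root is large. The function $\ff^\psi_\varphi$ is $O(|a|^2|b|^4|c|^2)$, and the modulus character is $|a|^6|b|^{10}|c|^6$. In Iwasawa coordinates the integrand is therefore $O(|a||b|^2|c|^{1/2})$ up to logarithms. So $\mathcal Z$ converges and is continuous on tempered Whittaker functions.

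Define
\[
J_\pi(f')=\int^*_{\rP Q}f'_{\pi_D}(\sw r)\psi_Q(r)\,dr,\qquad
J_\pi(f\otimes\varphi)=\mathcal Z\Big(\int_N^*f_\pi(n\,\cdot\,)\psi_N(n)\,dn,\ \varphi\Big).
\]
The first is $0$ if $\pi$ has no transfer. The second extends to all $\Phi$ by continuity.

\begin{Thm}\label{thm:local}
For every regular pair and every irreducible tempered representation $\pi$ of $\PGL_6(F)$, we have $J_\pi(f')=J_\pi(\Phi)$.
\end{Thm}

Let $(f',\Phi)$ be any matching pair in our class. Apply Proposition \ref{prop:singular} to $(hf',h\Phi)$ with $h=(1,x)$, and integrate over $x\in D^\times$. The left side becomes $\int_Qf'(\sw r)\psi_Q(r)\,dr$. By \eqref{eq:section}, the right side becomes the linear form that sends $f\otimes\varphi$ to $\mathcal Z(W,\varphi)$, where $W(g)=\int_{ZN}f(zng)\psi_N(n)$. The Plancherel formula and Section \ref{sec:JL} give
\begin{equation}\label{eq:plancherel}
\int\big(J_\pi(f')-J_\pi(\Phi)\big)\,d\mu(\pi)=0 .
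\end{equation}
The integrand is continuous. To prove the theorem it is enough to show that \eqref{eq:plancherel} persists when the integrand is multiplied by any member of a self-adjoint algebra of continuous functions that separates points and consists of functions bounded on its support.

\subsection{The non-Archimedean case}
Tempered representations of $G$ are determined by their cuspidal supports, so the Bernstein center provides such an algebra. The theorem follows from the next lemma.

\begin{Lem}
If $(f'_0,\Phi_0)$ is regular and $z$ lies in the Bernstein center, then $(zf'_0,z\Phi_0)$ matches.
\end{Lem}

\begin{proof}
Change notation so that the local data are the components at a place $v_0$ of data $F$, $D$, $\psi$ over a number field. We can arrange that $D$ ramifies at a real place $v_1$. (The local components of global characters are dense, and the statement is locally constant in $\psi_{v_0}$.) By density, it suffices to compare the orbital integrals at a point $x\in D^\times(F)^3$ with linearly independent entries.

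Choose $S$ containing $v_0$, $v_1$ and another finite place $v_2$. Complete $(f_0',\Phi_0)$ to a global regular pair whose orbital integrals at the places of $S\smallsetminus\{v_0\}$ are non-zero at $x$. We take $S$ so large that the entries of $x$ are units outside $S$. At $v_1$, take the orbital integral to be a coordinate of $x_1\wedge x_2\wedge x_3$ times an $\mathrm O(4)$-invariant cutoff function. By the construction in Lemma \ref{lem:regular}, $\Phi_{v_1}$ then takes values in the $\wedge^3$-isotypic subspace for $\mathrm O(4)$.

This subspace is $H_1$-stable. Its elements vanish on linearly dependent triples, since $\wedge^3\mathbb R^4$ has no non-zero vector fixed by $\mathrm O(2)$. As $D$ is anisotropic, the corresponding theta series are cuspidal, and hence decrease rapidly on $[H_1]$.

Let $m$ be a bounded Borel function on the compact space of Satake parameters outside $S$ of unitary representations. It defines equivariant operators on $L^2(G(F)\bs G(\ba))$ and $L^2(G'(F)\bs G'(\ba))$. By Sobolev's inequality and the rapid decrease just noted, $\cF(mK_{f'})(1)$ and $\Theta(mK_\Phi)(1)$ are the integrals of $m$ against two complex measures. They agree for $m\in\cH^S$, by Theorem \ref{thm:FL} and Lemma \ref{lem:geometric}. By the Stone--Weierstrass theorem they agree for all $m$.

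An isobaric representation is determined by its Satake parameters outside $S$ \cite{JS}. By Section \ref{sec:JL}, $z$ therefore acts on the vectors of our fixed level, in both spaces, through one and the same function $m$. Lemma \ref{lem:geometric} now gives
\[
\sum_{x'\in D^\times(F)^3}\big(O(x';zf')-O(x';z\Phi)\big)=0 .
\]
The sum converges absolutely. Shrinking the support of the orbital integral at $v_2$ to the point $x$ isolates the term $x'=x$.
\end{proof}

\subsection{The Archimedean case}
For $\eta\in C_c^\infty(F^\times)$, put
\[
\kappa_\eta f(g)=\int f(yg)\,\psi(\tr y)\,|\det y|^3\eta(\det y)\,dy
\]
on either group. This operator preserves our class of functions. Write $\eta=\int\widetilde\eta(\chi)\chi\,d\chi$, an integral over unitary characters, and regard characters as functions of $\det$. Then
\[
\kappa_\eta f'=\int\widetilde\eta(\chi)\,\chi^{-1}|\cdot|^{-3}\big(\chi|\cdot|^{-3}f'\big)^*d\chi ,
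\]
and the same formula gives $\epsilon\kappa_\eta\Phi$. By Corollary \ref{cor:fourier}, the operator $(\epsilon\kappa_\eta,\kappa_\eta)$ preserves matching.

The functional equation of \cite{GJ} carries the sign $\epsilon^3=\epsilon$ on $G'$. So this operator multiplies both $f'_{\pi_D}$ and $\Phi_\pi$ by the bounded continuous function
\[
m_\eta(\pi)=\int\widetilde\eta(\chi)\,\gamma(\tfrac12,\pi^\vee\otimes\chi^{-1},\psi)\,d\chi .
\]
The adjoint of $\kappa_\eta$ is built in the same way from the inverse of $f\mapsto f^*$. It also preserves matching, and it gives the multiplier $\overline{m_\eta}$.

The numbers $m_\eta(\pi)$ determine the gamma factors of all twists of $\pi$. As $\pi$ is tempered, they determine all $L(s,\pi\otimes\chi)$. The poles on $\operatorname{Re}s=0$ give the one-dimensional summands of the parameter of $\pi$, and the remaining factors give the two-dimensional ones. Thus the $m_\eta$ separate points. This finishes the proof of Theorem \ref{thm:local}.\qed

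\section{The Ginzburg--Rallis period}\label{sec:period}

Let $F$, $\pi$ and $S$ be as in Theorem \ref{thm:main}(1). For $\phi\in\pi$ put $W_\phi(g)=\int_{[N]}\phi(ng)\psi_N(n)\,dn$.

\subsection{Three known formulas}
Let $\phi,\phi'\in\pi^{\bK^S}$ and $\varphi=\varphi_S\otimes\bigotimes_{v\notin S}\varphi_v^0$. The Rankin--Selberg method gives \cite[Section 4]{LM}
\begin{equation}\label{eq:LM}
W_\phi(1)\overline{W_{\phi'}(1)}=\frac16\cdot\frac{\prod_{j=2}^6\zeta^S(j)}{L^S(1,\pi,\mathrm{Ad})}\int^*_{N(F_S)}\la\pi(n)\phi,\phi'\ra\psi_N(n)\,dn .
\end{equation}
Here $6$ is the Tamagawa number of $\PGL_6$.

Let $E(\ff_s)$ be the Siegel Eisenstein series on $\rP H$, parametrized so that it converges for $\operatorname{Re}s>2$ and has center $s=0$. Ginzburg and Rallis \cite{GR} prove that
\[
\int_{[\rP H]}\phi\,E(\ff_s)=\int_{N_H(\ba)\bs\rP H(\ba)}W_\phi(\sw_1g)\ff_s^\psi(g)\,dg .
\]
They show that for normalized unramified data the local factor is
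\[
\vol(\rP H(\fo_v))\,\frac{L(\frac{s+1}2,\pi_v,\wedge^3)}{\zeta_v(s+2)\zeta_v(2s+2)},
\]
and that at any place the local integral can be made non-zero at a given $s$. Our variable $s$ is that of \cite{Zh}. The estimate of Section \ref{sec:characters} shows that the integrals at $v\in S$ converge for $\operatorname{Re}s>-1$. Since $\vol(\rP H(\fo_v))=\vol(H_1(\fo_v))$ for $v\notin S$, we obtain
\begin{equation}\label{eq:GR}
\int_{[\rP H]}\phi\,E(\ff_\varphi)=\frac{L^S(\frac12,\pi,\wedge^3)}{\zeta^S(2)^2}\,\mathcal Z_S(W_\phi,\varphi_S).
\end{equation}

Finally, the Siegel--Weil formula \cite[Theorem 4.2]{HK} says that $E(\ff_\varphi)$ is twice the average of the theta series over $[\mathrm O(D)]$. We may average over $[\mathrm{SO}(D)]$ instead, because the determinant character of $\mathrm O(D_v)$ is not a quotient of $\cS(D_v^3)$ \cite{SZ}. The spaces $[\rP D^\times]^2$ and $[\rP H]$ have volumes $4$ and $2$. Both fiber over the compact group $\nr D^\times(\ba)/\nr D^\times(F)\,\ba^{\times2}$, and the fibers are covered by $[\mathrm{SO}(D)]$ and $[H_1]$. Hence, if $D$ is a division algebra,
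\begin{equation}\label{eq:SW}
\int_{[\rP D^\times]^2}\Theta(\phi\otimes\varphi)(h)\,dh=\int_{[\rP H]}\phi\,E(\ff_\varphi).
\end{equation}

If $D$ is split, the average is regularized by an element $\alpha$ of total mass $1$ in the spherical Hecke algebra of $\mathrm O(D_v)$, for one $v\notin S$. This operator makes the theta series decrease rapidly in the orthogonal variable \cite{I1}. Then \eqref{eq:SW} holds after $\alpha$ is applied to the function of $h$. Applying $\alpha$ does not change the integral of an integrable function.

\subsection{Proof of Theorem \ref{thm:main}(1)}
Let $C$ be the constant in front of the local integral in the theorem. Consider the two continuous forms on $\overline{\pi_D^{\bK^S}}\mathbin{\widehat\otimes}\pi_D^{\bK^S}$ given by
\begin{align*}
B_1(\overline{\phi_1}\otimes\phi_2)&=\overline{\cP(\pi_D(\sw)\phi_1)}\,\cP(\phi_2),\\
B_2(\overline{\phi_1}\otimes\phi_2)&=\int^*_{\rP Q(F_S)}\la\pi_D(\sw r)\phi_2,\phi_1\ra\psi_Q(r)\,dr .
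\end{align*}
We must show that $B_1=CB_2$.

Take a global regular pair. On $G'(F_S)$, the matrix coefficient attached to the tensor $K_{f',\pi}$ is $c\prod_{v\in S}f'_{v,\pi_{D,v}}$. The constant $c>0$ comes from the volumes of $\bK^S$ and of its center. The same constant occurs for $G$. In particular,
\[
B_2(K_{f',\pi})=c\prod_{v\in S}J_{\pi_v}(f'_v).
\]
The functions $\cF_\phi$ decrease rapidly on $[\rP D^\times]$. So we can integrate the identity of Proposition \ref{prop:cuspidal} over $[\rP D^\times]^2$, after applying $\alpha$ if $D$ is split. Using \eqref{eq:SW}, \eqref{eq:GR} and \eqref{eq:LM} in this order, we get
\[
B_1(K_{f',\pi})=C\,c\prod_{v\in S}J_{\pi_v}(\Phi_v).
\]

By Theorem \ref{thm:local} and Lemma \ref{lem:regular}, the distribution $f'_S\mapsto(B_1-CB_2)(K_{f',\pi})$ vanishes on $G'^\circ(F_S)$. At each place it is spectral and equivariant under $U^-\times U$. By Proposition \ref{prop:support}(1), it vanishes identically. The kernels $K_{f',\pi}$ span a dense subspace, so $B_1=CB_2$.\qed

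\subsection{Proof of Corollary \ref{cor:positive}}
If $\pi_D\ne0$, then $D$ splits wherever $\pi$ is unramified. So if the $L$-value is zero, all the periods vanish by Theorem \ref{thm:main}(1).

Suppose that the $L$-value is non-zero. At $s=0$, the local induced representation is generated by the sections $\ff_\varphi$ attached to the local quaternion algebras \cite[Section 4]{HK}. Thus for each $v\in S$ there is an algebra $D_v$ for which $\mathcal Z$ is non-zero on $\pi_v$. The global zeta integral of these data is non-zero, and hence so is the Eisenstein series. By \cite[Theorem 4.2(i)]{HK}, the $D_v$ come from a global algebra $D$ that is split outside $S$.

By Proposition \ref{prop:support}(2) and Lemma \ref{lem:regular}, $J_{\pi_v}(\Phi)\ne0$ for some regular pair at each $v\in S$. Theorem \ref{thm:local} shows that $\pi_v$ transfers to $G'(F_v)$ and that its local integral is not identically zero. The local integrals are positive semi-definite Hermitian forms \cite[Section 6]{SV}. Hence $\pi_D\ne0$, and the integral in Theorem \ref{thm:main}(1) is positive for some $\phi$. Since $L^S(1,\pi,\mathrm{Ad})>0$, we conclude that $\cP(\phi)\ne0$ and $L^S(\frac12,\pi,\wedge^3)>0$.\qed

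\appendix

\section{Supports of spectral distributions}\label{app}

\subsection{A condition on conormal vectors}
Let $F$ be local and let $A$ be $F$ or $D$. Let $P=MU$ be the upper triangular subgroup of $\GL_r(A)$. Grade $\fg=M_r(A)=\bigoplus\fg_i$ by the diagonals, so that $\mathfrak u=\bigoplus_{i>0}\fg_i$. Let $\se\in\fg_{-1}$ have all its entries equal to $1$. Then $\psi_U(1+X)=\psi(\tr\se X)$. Replacing $\psi$ by $\psi^{-1}$ affects nothing below.

\begin{Lem}\label{lem:conormal}
Let $B$ be spectral and left $(U,\psi_U)$-equivariant, and let $g\in\supp B$. Suppose that near $g$ the support lies in a left $P$-stable subvariety $\Omega$ that is smooth at $g$. Let $Y\in\fg$ satisfy $\tr YX=0$ whenever $Xg$ is tangent to $\Omega$, and let $Y_1$ be its component in $\fg_1$. Then $\se+Y_1$ is nilpotent.
\end{Lem}

\begin{proof}
Note that $Y\in\mathfrak u$. Suppose that $\se+Y_1$ is not nilpotent.

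\emph{The Archimedean case.} We use transversal orders, as in \cite{Sha}. If $F=\mathbb C$, we use holomorphic vector fields. The odd powers of $\se+Y_1$ have trace zero, so $\tr(\se+Y_1)^{2l}\ne0$ for some $l\ge1$. Take a central element of the enveloping algebra with symbol $\tr X^{2l}$, and write it so that the factors from $\mathfrak u$ act on $B$ first. These factors act by scalars, which are zero on $\fg_{\ge2}$.

Each monomial has weight $0$ and degree at most $2l$. A monomial that survives therefore has at most $l$ factors of negative weight. It has exactly $l$ only if it consists of $l$ factors from $\fg_1$ and $l$ from $\fg_{-1}$. As $\fg_0$ is tangent to $\Omega$, the resulting operator has transversal order at most $l$. Its transversal symbol at $Y$ is a non-zero multiple of $\tr(\se+Y_1)^{2l}$. So it raises the transversal order of $B$ near $g$ by $l$. This is impossible, because $B$ is an eigendistribution.

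\emph{The non-Archimedean case.} We use compact subgroups of the kind that appear in \cite{MW1}. Let $\Lambda=M_r(\fo_A)$, where $\fo_A$ is a maximal order. Let $\Lambda^\perp$ be the dual lattice and $K_m=1+\varpi^m\Lambda$. Fix $c>0$ such that the compact set $\Xi=\se+Y_1+\varpi^c\Lambda^\perp$ contains no nilpotent element. Let $m$ be large and put $n=m+c$.

The characters $1+X\mapsto\psi(\pm\varpi^{-n}\tr(\se+Y_1)X)$ of $K_m$ do not occur in $\pi$. Indeed, $\pi$ is spanned by the translates of a vector fixed by some $K_{m_0}$. A character that occurs is therefore trivial on some $K_m\cap yK_{m_0}y^{-1}$. Then $\varpi^{-n}\Xi$ meets a conjugate of $\varpi^{-m_0}\Lambda^\perp$. For large $m$, the characteristic polynomials rule this out.

Conjugate $K_m$ by $\diag(1,\varpi^n,\varpi^{2n},\dots)$. We obtain a group $J=(J\cap U^-)(K_m\cap M)(J\cap U)$ with the character
\[
\chi(1+X)=\psi(\tr(\se+\varpi^{-2n}Y_1)X).
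\]
The distribution $B$ kills every left $(J,\chi)$-eigenfunction. Since $\chi=\psi_U$ on $J\cap U$, averaging over $J\cap U$ shows that $B$ kills every left $(J\cap MU^-,\chi)$-eigenfunction.

Let $\rho$ be an analytic function near $g$ that vanishes on $\Omega$ and has differential $Y$ at $g$. Choose a small ball around $g$ on which $d\rho\in Y+\varpi^c\Lambda^\perp$. For a test function $f$ on this ball, put
\[
f_m=f\cdot1_{K_{m+n}\Omega}\cdot\psi(\varpi^{-2n}\rho).
\]
Then $f_m=f$ on $\Omega$, so $B(f_m)=B(f)$. For large $m$, Taylor's formula gives
\[
f_m((1+X)y)=\psi(\varpi^{-2n}\tr YX)f(y)\qquad(y\in\Omega,\ X\in\varpi^{m+n}\Lambda).
\]
Thus $f_m$ is invariant under $K_m\cap M$, which preserves $\Omega$. It transforms by $\chi$ under $J\cap U^-\subset K_{m+n}$, because the components of $J\cap U^-$ in $\fg_{\le-2}$ are divisible by $\varpi^{m+2n}$. Hence $B(f)=0$, contrary to $g\in\supp B$.
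\end{proof}

\subsection{Proof of Proposition \ref{prop:support}}
After a left translation by the long Weyl element, the left equivariance is under the upper unipotent group. Suppose that $B\ne0$. Among the double cosets that meet $\supp B$, choose one, $\Omega$, of maximal dimension. We use $P\times P$ double cosets in (1) and $P\times H_1$ double cosets in (2). Then $\Omega$ is not open, and Lemma \ref{lem:conormal} applies at every $g\in\Omega\cap\supp B$. Below, $E_{ab}$ sends the basis vector $e_b$ to $e_a$ and kills the others.

\emph{Part (2).} The element $g$ transports the symplectic form. In a suitable basis adapted to the standard flag, the new form pairs $e_i$ only with $e_{\jmath(i)}$, where $\jmath$ is an involution without fixed points. The conormal vectors of $\Omega$ are the self-adjoint elements of $\mathfrak u$. The open double coset corresponds to $\jmath=(12)(34)\cdots$.

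Let $i$ be the first odd index with $\jmath(i)\ne i+1$, and write $\jmath(i)=l+1$. Then $\jmath(l)>i$. So $Y=E_{l,l+1}+cE_{i,\jmath(l)}$ is conormal for a suitable $c$. If $\jmath(l)=i+1$, then $l\ge i+2$. In all cases $\se+Y_1$ is block lower triangular with an invertible diagonal block in rows $l$ and $l+1$. This contradicts the lemma.

\emph{Part (1).} Let $V_\bullet$ be the standard flag and $V'_\bullet=gV_\bullet$. The maps $\se$ and $\se'=g\se g^{-1}$ induce isomorphisms $\mathrm{gr}_i\to\mathrm{gr}_{i+1}$ and $\mathrm{gr}'_j\to\mathrm{gr}'_{j+1}$. Choose a bigrading $\bigoplus V_{ij}$ that splits both flags. The conormal space of $\Omega$ is $\mathfrak u\cap g\mathfrak ug^{-1}$, and the lemma gives $\tr\se Y=0$ on it. Taking $Y\in\operatorname{Hom}(V_{i+1,j},V_{i,j'})$ with $j'<j$, we see that $\se$ preserves the filtrations induced by $V'_\bullet$ on the $\mathrm{gr}_i$. By symmetry, $\se'$ preserves the filtrations induced by $V_\bullet$ on the $\mathrm{gr}'_j$.

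Let $i$ be minimal with $V_i\cap V'_{k-i}\ne0$, and put $j=k-i$. Then $V_{i-1}$ is a complement of $V'_{j+1}$, so $V_i\cap V'_{j+1}\cong\mathrm{gr}_i$. The dimension of the image of $V_i$ in $\mathrm{gr}'_l$ is non-decreasing in $l$, and it is non-zero for some $l\le j$. If $D$ is a division algebra, this is already impossible, since $\mathrm{gr}_i$ has dimension $1$ over $D$.

Let $D$ be split, so that each graded piece is a plane over $F$. Then the images of $V_i$ in $\mathrm{gr}'_j$ and $\mathrm{gr}'_{j+1}$ are lines $\ell_j$ and $\ell_{j+1}$. The images of $V'_j$ in $\mathrm{gr}_i,\dots,\mathrm{gr}_k$ have non-decreasing dimensions that start with $1$ and add up to $2j$. These dimensions must be $1,1,2,\dots,2$. We can therefore choose basis vectors
\[
e_1\in V_{i,j},\qquad e_2\in V_{i,j+1},\qquad e_3\in V_{i+1,j+1},\qquad e_4\in V_{i',j}\quad(i'>i).
\]
On $\mathrm{gr}'_j$ we have $\se'e_1=\alpha e_2$ and $\se'e_4\in\beta e_3+Fe_2$, with $\alpha\beta\ne0$.

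Near $g$, the support lies in the left $P$-stable subvariety of $\Omega$ defined by $\se'\ell_j=\ell_{j+1}$. For $X\in g\mathfrak pg^{-1}$, the linearization of this equation is $\beta X_{41}=\alpha X_{32}$. So the subvariety is smooth at $g$, and $Y=\beta E_{14}-\alpha E_{23}$ is conormal to it. The only non-zero block of $Y_1$ maps $\mathrm{gr}_{i+1}$ to $\mathrm{gr}_i$. The endomorphism $Y_1\se$ of $\mathrm{gr}_i$ preserves $Fe_1$ and is non-zero on the quotient. Hence $\se+Y_1$ is not nilpotent, and this contradicts the lemma.\qed

\end{document}
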